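\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\sd}{\mathsf d}
\newcommand{\sk}{\mathsf k}
\newcommand{\sw}{\mathsf w}
\newcommand{\sff}{\mathsf f}
\newcommand{\sH}{\mathsf H}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bp}{\mathbf p}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\re}{Re}

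\begin{document}

\title[Quantum order by disorder at fixed spin]{Long-Range Order from Quantum Fluctuations in Kitaev--Heisenberg Ferromagnets at Fixed Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum Heisenberg ferromagnets in dimension $d\ge2$ with a weak bond-dependent exchange that gives all uniform classical configurations the same energy. Zero-point fluctuations have long been expected to lift this degeneracy and to order the magnet along selected directions. We prove this ``quantum order by disorder'' for every spin, including spin $\frac12$, in infinite volume at fixed small coupling, at zero and at low positive temperature. The selected directions are the maxima, assumed non-degenerate, of a capacity-type functional of a two-magnon scattering problem. For the Kitaev--Heisenberg ferromagnet on the honeycomb, triangular and cubic lattices, every ergodic equilibrium state is almost fully polarized along a cubic axis, and at least six such states coexist. The proof uses neither reflection positivity nor a cluster expansion.
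\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Place a quantum spin $\mathbf S_x$ of size $S\in\{\frac12,1,\frac32,\dots\}$ at each site of a periodic graph with vertex set $\Z^d\times\{1,\dots,p_0\}$, $d\ge2$, and set $s_x=\mathbf S_x/S$. The Hamiltonian is the sum over bonds
\begin{equation}\label{H}
H=H^0+\lambda W,\qquad H^0=\sum_{e=\{x,y\}}(1-s_x\cdot s_y),\qquad W=\sum_{e=\{x,y\}}s_x\cdot K_es_y .
\end{equation}
Here $\lambda>0$, and $(K_e)$ is a translation-invariant family of real symmetric $3\times3$ matrices with
\begin{equation}\label{iso}
\sum_{e\ni x}K_e=0\qquad\text{for every site }x .
\end{equation}
We write $[x]\in\Z^d$ for the unit cell of $x$, identify subsets of $\Z^d$ with the sites above them, and measure distances in the maximum norm. We assume that bonds have length at most one and that every box induces a connected graph.

\subsection{Physical models and motivations}
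For $n\in\Sph$, let $|n\rangle$ be the coherent state with $n\cdot s\,|n\rangle=|n\rangle$, and let $\Omega_n=\bigotimes_x|n\rangle$. By \eqref{iso}, every $\Omega_n$ has energy zero, although $H$ need not have any continuous symmetry. The problem is to decide whether the system orders and, if so, along which $n$.

The main example is the \emph{Kitaev--Heisenberg ferromagnet} on the honeycomb, triangular or cubic lattice. On the last it is also called the Heisenberg--compass model. Each of these lattices has three bond directions $\gamma=1,2,3$. With $\mathbf e_1,\mathbf e_2,\mathbf e_3$ the axes of spin space, one takes
\begin{equation}\label{KH}
K_e=\pm\big(\mathbf e_\gamma\otimes\mathbf e_\gamma-\tfrac13I\big)\qquad\text{for $e$ of direction }\gamma ,
\end{equation}
with one overall sign. The term $\frac13I$ only changes the Heisenberg coupling.

\subsection{The two-magnon problem}
Complete $n$ to a positively oriented orthonormal basis $(n',n'',n)$ and put $\zeta=n'+in''$. Let $E_1$ contain one bond from each translation class. For a complex, symmetric, translation-invariant function $f(x,y)$, define
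\[
\mathcal D(f)=4S\sum_{\{x,y\}\in E_1}\Big(\sum_{z\ne x,y}|f(x,z)-f(y,z)|^2+\big(1-\tfrac1{2S}\big)\sum_{z\in\{x,y\}}|f(x,z)-f(y,z)|^2\Big).
\]
This is the exchange energy of two magnons with total momentum zero. For $S=\frac12$ the diagonal values drop out, reflecting the hard core of the magnons. The effective anisotropy is
\begin{equation}\label{kappa}
\kappa(n)=\sup_{f\text{ of finite range}}\Big\{2\re\sum_{e=\{x,y\}\in E_1}\overline{\zeta\cdot K_e\zeta}\;f(x,y)-\mathcal D(f)\Big\},\qquad \kappa_*=\max_{\Sph}\kappa .
\end{equation}
It is finite by Lemma~\ref{lem:closed}. It is a Hermitian form in the numbers $\zeta\cdot K_e\zeta$, so it is smooth and does not depend on the choice of $n',n''$.

\subsection{Equilibrium states}
An \emph{equilibrium state} at temperature $T\ge0$ is a translation-invariant state of the infinite system that minimizes the free energy per unit cell. We denote the minimum by $\mathfrak f(\lambda,T)$. We use the following standard facts \cite[Sections 4.3 and 6.2]{BR}. Equilibrium states are the translation-invariant KMS states if $T>0$, and the translation-invariant ground states if $T=0$. The number $\mathfrak f$ is the limit of the finite-volume free energies per unit cell. Equilibrium states form a non-empty compact convex set whose extreme points are ergodic. In an ergodic state, spatial averages of local observables have vanishing variance.

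\subsection{Literature overview}

\subsubsection{Order by disorder}
Van Vleck \cite{VV} proposed in 1937 that a bilinear coupling with no classical anisotropy produces cubic anisotropy at second order. Spin-wave treatments of ferromagnets followed in \cite{Te,BCN80}, and the general mechanism was formulated in \cite{Vi,Sh,He}. The Kitaev--Heisenberg model was put forward for iridium oxides in \cite{CJK}. The selection of the cubic axes in models of this type is supported by spin-wave theory and numerics; see \cite{CK,RMM}, and \cite{KHGR} for the square lattice. These arguments compare approximate energies and do not prove long-range order.

\subsubsection{Rigorous results}
Selection by thermal fluctuations in classical models was proved in \cite{BCK,BCN}. Biskup, Chayes and Starr \cite{BCS} transferred such results to quantum models with large $S$, at temperatures where the selection is still thermal. These works require reflection positivity, which fails for the quantum ferromagnet \cite{Sp}.

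Quantum Pirogov--Sinai theory \cite{BKU,DFF} can treat degeneracies lifted by quantum effects \cite{DFFR,KU}, but it perturbs a classical Hamiltonian with discrete local states. Our unperturbed Hamiltonian is gapless and non-commuting. Moreover, the perturbation, of size $\lambda$, is much larger than the anisotropy of size $\lambda^2$ that it generates.

Kennedy \cite{Ke} proved long-range order for an arbitrarily weak easy-axis anisotropy, which is already present classically. Spontaneous magnetization of the isotropic model for $d\ge3$ is the subject of the recent preprint \cite{OAI}. There no direction is preferred, and for $d=2$, $T>0$ the Mermin--Wagner theorem excludes order. We know of no earlier proof that quantum fluctuations select an ordered phase from a continuous accidental degeneracy at fixed spin.

\subsubsection{Pair correlations in the Bose gas}
Our starting point is the mechanism behind the derivation of the Euler equations by Chong, Shen and Zhang \cite{CSZ}, which builds on \cite{BOS}. A coherent state is dressed by a pair-excitation unitary whose kernel solves a two-body scattering problem. The dressing does not affect the macroscopic density. Its kinetic energy, however, becomes a macroscopic potential energy, with a capacity as coefficient. We apply this idea to magnons, and the resulting potential is $-\lambda^2\kappa(n)$.

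\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume \eqref{iso}. Assume that $\kappa$ attains its maximum on a finite set $\cW=\{n_1,\dots,n_q\}$, with non-degenerate Hessian at each point. For every $\eta>0$ there are $\lambda_0,\delta>0$ such that the following holds whenever $0<\lambda\le\lambda_0$ and $0\le T\le\delta\lambda^2$.
\begin{enumerate}
\item[(i)] For every ergodic equilibrium state $\omega$ there is $j$ with $|\omega(s_x)-n_j|\le\eta$ for all $x$.
\item[(ii)] Every equilibrium state satisfies $\omega(s_x\cdot s_y)\ge1-\eta$ for all $x,y$.
\item[(iii)] $|\mathfrak f(\lambda,T)+\kappa_*\lambda^2|\le\eta\lambda^2$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Kitaev--Heisenberg ferromagnets]\label{thm:KH}
For \eqref{KH} on the honeycomb, triangular or cubic lattice, with any $S$ and either sign,
\[
\kappa(n)=\mathfrak c\,\Big(1+\sum_{\gamma=1}^3(n\cdot\mathbf e_\gamma)^4\Big)\qquad\text{with }\mathfrak c>0 .
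\]
Theorem~\ref{thm:main} applies with $\cW=\{\pm\mathbf e_1,\pm\mathbf e_2,\pm\mathbf e_3\}$, and all six directions occur in (i). In particular, for $\eta\le\frac12$ there are at least six distinct ergodic equilibrium states.
\end{theorem}

\begin{remark}
The equilibrium state is unique at high temperature, so Theorem~\ref{thm:KH} gives a phase transition, also in two dimensions. The constant $\mathfrak c$ of the cubic lattice is computed in Appendix~\ref{app}.
\end{remark}

\begin{remark}
We do not expect the temperature range to be optimal. We do not prove that there are exactly six states, or that they are gapped. The square-lattice compass model of \cite{KHGR} has a classical easy plane, violates \eqref{iso}, and is not covered.
\end{remark}

\subsection{Outline, novelties, and notations}

\subsubsection{Outline}\

\noindent\textbf{Step 1. Dressing (Sections \ref{sec:two} and \ref{sec:normal}).} A unitary built from the two-magnon problem turns $H$, up to a constant, into a sum of non-negative local terms. Like a modulated energy, these terms control the exchange energy and the distance to $\cW$.

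\noindent\textbf{Step 2. Walls and cuts (Section \ref{sec:walls}).} On scales much larger than $\lambda^{-1}$, a domain wall costs far more than a cut through a single phase.

\noindent\textbf{Step 3. Contours (Sections \ref{sec:contours} and \ref{sec:proof}).} We bound the free energy of any region from below by the exact bulk value, up to a small surface term. Peierls estimates follow.

\subsubsection{Novelties}
Step 1 leaves an error proportional to the volume, which exceeds the wall energy of a large domain. One also cannot flip a domain by a symmetry, because exchanging two spin axes in \eqref{KH} requires moving the lattice. Step 3 resolves both difficulties and is the main new ingredient. Its induction over regions is in the spirit of Zahradn\'{\i}k \cite{Za}. In place of the cluster expansion we use a random tiling, Matheron's dead leaves model \cite{Ma}, together with a weak measurement of contours. A quantum Peierls condition for gapless magnets appears, in a different setting, in \cite{YL}. Step 1 uses Varadhan's decomposition of closed forms \cite{Va}. Step 2 uses the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL} and De Giorgi's averaging over layers.

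\subsubsection{Notations}
Constants $c,C>0$ depend only on the graph, $S$ and $(K_e)$. Constants $C'$ may also depend on the auxiliary parameters $\delta,\xi$, but never on $\lambda$, $T$ or the volume. Translations are denoted by $\tau_z$, and the von Neumann entropy by $\sS$. For $x\neq y$ we write $h_{xy}=1-s_x\cdot s_y\ge0$. We set $\sd_e=h_e^{1/2}$ and $H_D^0=\sum_{e\subset D}h_e$. The \emph{symbol} of a local operator $A$ is the polynomial $\sigma_A(n)=\av{\Omega_n,A\Omega_n}$. Identities between periodic sums of local operators are meant on all sufficiently large tori compatible with the period.

\section{The Two-Magnon Scattering Problem}\label{sec:two}

\subsection{Preliminary estimates}
The second part of the next lemma is a standard path estimate; compare \cite{CGS}.

\begin{lem}\label{lem:basic}
Let $D$ be a box.
\begin{enumerate}
\item[(i)] If $A=A^*$ is supported in $D$ and $\sigma_A\equiv0$, then $A=\sum_{e\subset D}(a_e^*\sd_e+\sd_ea_e)$ for some $a_e$ supported in $D$.
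\item[(ii)] If all sides of $D$ are comparable to $r$, then $\sum_{x\ne y\in D}h_{xy}\le Cr^{d+2}H_D^0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The kernel of $H^0_D$ is the irreducible representation of maximal spin. Let $P$ project onto it. An operator on this representation is determined by its coherent-state expectations, so $PAP=0$. Take $a_e=\sd_e(H^0_D)^{-1}(1-P)A(1+P)/2$.

(ii) The swap $T_e$ of the two spins of $e$ is the identity on $\ker h_e$, so $\|(T_e-1)\psi\|\le C\|\sd_e\psi\|$. Given a self-avoiding path from $x$ to $y$, a product of swaps along it conjugates $h_{xy}$ to the first bond term of the path. Hence $\|h_{xy}^{1/2}\psi\|\le C\sum_{e\in\text{path}}\|\sd_e\psi\|$. Use paths that adjust one coordinate at a time. They have length at most $Cr$, and each bond lies on at most $Cr^{d+1}$ of them. Now apply Cauchy--Schwarz.
\end{proof}

We shall measure each spin with the resolution of the identity $(2S+1)|n\rangle\langle n|\,dn/4\pi$, and record the outcome as $\mu_x=(1+1/S)n$. Thus $|\mu_x|\le3$. For a function $F$ of the outcomes, let $\Op(F)$ be the operator whose expectation in any state is the mean of $F$. The map $\Op$ preserves positivity. By \cite{Li}, $\Op(\mu_{x_1}^{\alpha_1}\cdots\mu_{x_k}^{\alpha_k})=s_{x_1}^{\alpha_1}\cdots s_{x_k}^{\alpha_k}$ for distinct sites.

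For a probability vector $w$ on the sites put $u_w=\sum_xw(x)\mu_x$, and write $u_D$ if $w$ is uniform on $D$. Separating coinciding sites gives
\begin{equation}\label{mom}
\Op|u_w|^2\le1+9\|w\|_\infty,\qquad \Op(u_w\cdot u_{w'})\ge1-\|w\|_\infty-\sum_{x\ne y}w(x)w'(y)h_{xy}.
\end{equation}
Consequently, for $n\in\Sph$,
\begin{align}
\Op|u_w-u_{w'}|^2&\le C(\|w\|_\infty+\|w'\|_\infty)+2\sum_{x\ne y}w(x)w'(y)h_{xy},\label{uu}\\
\Op|u_w-n|^2&\le 9\|w\|_\infty+2\sum_xw(x)(1-n\cdot s_x).\label{un}
\end{align}

\subsection{The corrector}
A family $(a_e)$ of operators or vectors is \emph{covariant} if $a_{e+z}=\tau_za_e$. A finite family $(y_e)$ has the covariant periodization $y^{\rm per}_e=\sum_z\tau_zy_{e-z}$. By \eqref{iso}, the operator
\[
W_0=\tfrac12\sum_{[x]=0}\ \sum_{e=\{x,y\}}s_x\cdot K_es_y
\]
has symbol zero. Applying Lemma~\ref{lem:basic}(i) and periodizing, we obtain a covariant family of local operators $\sw_e$ with
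\begin{equation}\label{Wdiv}
W=\sum_e(\sw_e^*\sd_e+\sd_e\sw_e).
\end{equation}

Let $\mathcal H_n$ be the completion of the space of \emph{local vectors} $A\Omega_n$. It is graded by the number of magnons, that is, of lowering operators $S_x^-$ relative to $n$. Covariant families in $\mathcal H_n$ form a Hilbert space with norm $\|\beta\|^2=\sum_{e\in E_1}\|\beta_e\|^2$. This section proves the following.

\begin{prop}\label{prop:corr}
For every $\delta>0$ there are a local $A=A^*$ and a covariant family of local operators $a_e$ such that, with $\cA=\sum_z\tau_zA$ and $G_e=i[\sd_e,\cA]$,
\begin{equation}\label{first}
W+i[H^0,\cA]=\sum_e(a_e^*\sd_e+\sd_ea_e),
\end{equation}
and, for all $n\in\Sph$,
\begin{equation}\label{second}
\|a\Omega_n\|^2\le\delta,\qquad \big|2\re\av{\sw\Omega_n,G\Omega_n}+\|G\Omega_n\|^2+\kappa(n)\big|\le\delta .
\end{equation}
\end{prop}

We first fix $n$. Let $\mathcal X$ consist of the families $(\nabla g)_e=\sum_z\sd_e\tau_zg$ with $g$ a local vector; the sum is finite. Let $\mathcal Y$ consist of the periodizations of finite families of local vectors with $\sum_e\sd_ey_e=0$. Since $\av{y^{\rm per},\beta}=\sum_e\av{y_e,\beta_e}$, we have $\mathcal X\perp\mathcal Y$.

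\begin{lem}\label{lem:closed}
The family $\sw\Omega_n$ lies in the closure of $\mathcal X+\mathcal Y$. Its projection $\alpha_n$ onto $\overline{\mathcal X}$ satisfies $\|\alpha_n\|^2=\kappa(n)$.
\end{lem}

\begin{proof}
Let $\beta\perp\mathcal Y$. For each box $D$, the family $(\beta_e)_{e\subset D}$ is orthogonal to the kernel of $y\mapsto\sum_{e\subset D}\sd_ey_e$. This map acts on a finite-dimensional tensor factor. Hence there is $\psi_D$ with $\beta_e=\sd_e\psi_D$ for all $e\subset D$. For large $D$,
\begin{equation}\label{pair}
\av{\sw\Omega_n,\beta}=\av{W_0\Omega_n,\psi_D}.
\end{equation}
Only the one- and two-magnon parts of $\psi_D$ contribute. Write them as
\[
\sum_x\phi(x)S_x^-\Omega_n\qquad\text{and}\qquad\tfrac12\sum_{x,y}f(x,y)S_x^-S_y^-\Omega_n .
\]
The increments of $\phi$ and $f$ when one magnon crosses $e$ are determined by $\beta_e$. Every cycle of such moves takes place in some box. We may therefore define $\phi$ and $f$ on all configurations, independently of $D$, with translation-invariant increments. By \eqref{iso}, additive constants do not affect \eqref{pair}. A two-site computation shows that the two-magnon part of $\|\beta_e\|^2$ is the summand of $\mathcal D(f)$ belonging to $e$.

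For fixed $z\in\Z^d$, the difference $f(x+z,y+z)-f(x,y)$ is constant, because the configuration graph is connected. It is a sum of boundedly many increments, and these tend to zero as $|[x]-[y]|\to\infty$ by square summability. So $f$ is translation invariant.

Next, $f$ is a $\mathcal D$-limit of functions of finite range. Fix a site $o$. Set $F(z)=f(o,o+z)$ for $z\ne0$, and $F(0)=0$. Then $F$ is even, $\nabla F\in\ell^2(\Z^d)$, and $f(x,y)-F([y]-[x])$ is square summable modulo translations. The latter function can be truncated. The Fourier transform of the curl-free field $\nabla F$ is pointwise proportional to $(e^{ik_j}-1)_{j}$. So $\nabla F$ is an $\ell^2$-limit of gradients of finitely supported functions, which we may take even. Thus the two-magnon part of $\beta$ belongs to $\overline{\mathcal X}$.

We now evaluate \eqref{pair}, using $s\,|n\rangle=n|n\rangle+\frac{\zeta}{2S}S^-|n\rangle$. The one-magnon contribution is
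\[
\tfrac12\sum_{[x]=0}\ \sum_{e=\{x,y\}}\overline{n\cdot K_e\zeta}\,\big(\phi(x)+\phi(y)\big).
\]
By \eqref{iso} we may replace $\phi(x)+\phi(y)$ by $\phi(y)-\phi(x)$. Each bond class occurs once in each orientation, so the sum vanishes. Therefore
\[
\av{\sw\Omega_n,\beta}=\sum_{e=\{x,y\}\in E_1}\overline{\zeta\cdot K_e\zeta}\;f(x,y).
\]
If also $\beta\perp\mathcal X$, its two-magnon part vanishes and this pairing is zero. This proves the first claim. The second follows from $\|\alpha_n\|^2=\sup_{\beta\in\mathcal X}\{2\re\av{\sw\Omega_n,\beta}-\|\beta\|^2\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
We look for $a=\sw+G+Y^{\rm per}$, where $(Y_e)$ is a finite family of local operators with $\sum_e\sd_eY_e=0$. Then \eqref{first} follows from \eqref{Wdiv} and $i[h_e,\cA]=G_e\sd_e+\sd_eG_e$. For every $n$ we have $G\Omega_n=\nabla(iA\Omega_n)\in\mathcal X$ and $Y^{\rm per}\Omega_n\in\mathcal Y$. So the second quantity in \eqref{second} equals $\|\alpha_n+G\Omega_n\|^2\le\|a\Omega_n\|^2$. It remains to make $\|a\Omega_n\|$ uniformly small.

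Fix $n_0$. By Lemma~\ref{lem:closed}, choose $g\perp\Omega_{n_0}$ and $y$ with $\|\sw\Omega_{n_0}+\nabla g+y^{\rm per}\|<\sqrt\delta/2$. On a box containing their supports, set
\[
iA=|g\rangle\langle\Omega_{n_0}|-|\Omega_{n_0}\rangle\langle g|,\qquad Y_e=|y_e\rangle\langle\Omega_{n_0}| .
\]
Then $\|a\Omega_n\|<\sqrt\delta/2$ near $n_0$. Cover $\Sph$ by finitely many such neighbourhoods, with operators $A^l,G^l,Y^l$. Let $\chi_l$ be real polynomials that are uniformly close to a subordinate partition of unity. By convexity,
\begin{equation}\label{pou}
\sup_n\Big\|\sw\Omega_n+\sum_l\chi_l(n)\big(G^l+Y^{l,\rm per}\big)\Omega_n\Big\|<\sqrt\delta .
\end{equation}

Let $D$ be a large cube disjoint from the supports of all $A^l$ and $Y^l$. Let $\hat\chi_l$ be the symmetrized polynomial $\chi_l$ of the average spin in $D$. Put $A=\sum_lA^l\hat\chi_l$ and $Y=\sum_lY^l\hat\chi_l$. As $D$ grows, $\|(\hat\chi_l-\chi_l(n))\Omega_n\|\to0$ uniformly in $n$. If $e$ does not meet the support of $A^l$, then $\sd_eA^l\hat\chi_l\Omega_n=A^l[\sd_e,\hat\chi_l]\Omega_n$. This vanishes unless $e$ has exactly one endpoint in $D$, and then it is $O(|D|^{-1})$. These terms have total norm $O(|\partial D|/|D|)$. Hence $a\Omega_n$ converges uniformly to the vector in \eqref{pou}.
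\end{proof}

\section{Pair Dressing of the Hamiltonian}\label{sec:normal}

From now on we assume the hypotheses of Theorem~\ref{thm:main}. Put $\varrho(u)=\dist(u,\cW)^2$ for $u\in\R^3$. Then $c\varrho\le\kappa_*-\kappa\le C\varrho$ on $\Sph$.

\begin{prop}\label{prop:normal}
Let $\delta>0$. There are an integer $p$ and a cube $B$, with side divisible by $p$ and $|B|\ge1/\delta$, such that for all small $\lambda$
\[
U^*HU=\sum_{z\in p\Z^d}\Big(\tau_z\sk-\lambda^2p^d(\kappa_*+5\delta)\Big).
\]
Here $U$ is a $p\Z^d$-periodic unitary circuit of finite depth with $\|U^*s_xU-s_x\|\le C'\lambda$. The operator $\sk$ is supported in $B$, has norm at most $C'$, and satisfies
\begin{equation}\label{twosided}
c\Big(\mathfrak h+\lambda^2p^d\Op\varrho(u_B)\Big)\le\sk\le C\Big(\mathfrak h+\lambda^2p^d\big(\Op\varrho(u_B)+\delta\big)\Big),
\end{equation}
where $\mathfrak h$ is a non-negative combination of the $h_e$, $e\subset B$, with $\sum_{z\in p\Z^d}\tau_z\mathfrak h=2H^0$. The constants $c,C$ do not depend on $\delta$.
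\end{prop}

We need to turn inequalities between symbols into operator inequalities.

\begin{lem}\label{lem:symbol}
Let $A=A^*$ be local, let $F$ be continuous on $\R^3$ with $\sigma_A\ge F$ on $\Sph$, and let $\delta>0$. For every sufficiently large cube $B$ containing the support of $A$, there is a constant $C_B$ with $A\ge\Op F(u_B)-\delta-C_BH_B^0$.
\end{lem}

\begin{proof}
Extend $\sigma_A$ to a real polynomial and add a large multiple of $(1-|u|^2)^2$. This gives a polynomial $P$ with $P=\sigma_A$ on $\Sph$ and $P\ge F-\delta/3$ on $\{|u|\le3\}$. In $\Op P(u_B)$, replace each average over tuples of sites by the average over distinct sites. The error is $O(|B|^{-1})$, and the resulting operator $\tilde A$ has symbol $\sigma_A$. By Lemma~\ref{lem:basic}(i) and Cauchy--Schwarz, $A-\tilde A\ge-\delta/3-C_BH_B^0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Take $A$ and $a$ from Proposition~\ref{prop:corr}, and let $p$ exceed the diameter of the support of $A$. Define, in some fixed order,
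\[
U=\prod_{y\in\{0,\dots,p-1\}^d}\exp\Big(i\lambda\sum_{z\in p\Z^d}\tau_{y+z}A\Big).
\]
For local $X$, the operator $U^*XU$ is supported in a set independent of $\lambda$, and
\[
U^*XU=X+i\lambda[X,\cA]-\tfrac{\lambda^2}2[[X,\cA],\cA]+\lambda^2[X,\mathcal C]+O(\lambda^3).
\]
Here $\mathcal C$ is a periodic sum of local operators arising from the ordering.

Let $E_p$ consist of the translates of $E_1$ by $\{0,\dots,p-1\}^d$, and set $\bar h=\sum_{e\in E_p}h_e$. By \eqref{Wdiv} and \eqref{first}, $U^*HU=\sum_{z\in p\Z^d}\tau_z\sk^\circ$ with
\[
\sk^\circ=\bar h+\lambda\sum_{e\in E_p}(a_e^*\sd_e+\sd_ea_e)+\lambda^2V_2+O(\lambda^3).
\]
Since $\sd_e\Omega_n=0$, the commutator $[h_e,\mathcal C]$ has symbol zero, and
\[
p^{-d}\sigma_{V_2}(n)=2\re\av{\sw\Omega_n,G\Omega_n}+\|G\Omega_n\|^2 .
\]
We also have $\pm\lambda(a_e^*\sd_e+\sd_ea_e)\le\frac12h_e+2\lambda^2a_e^*a_e$. By \eqref{second}, the symbols of $\kappa_*+p^{-d}(V_2\pm2\sum_{E_p}a_e^*a_e)$ lie between $c\varrho-3\delta$ and $C\varrho+3\delta$. Lemma~\ref{lem:symbol} gives, for $B$ large and then $\lambda$ small,
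\begin{align*}
\sk^\circ+\lambda^2p^d(\kappa_*+5\delta)&\ge\tfrac12\bar h+c\lambda^2p^d\Op\varrho(u_B)-C'\lambda^2H_B^0,\\
\sk^\circ+\lambda^2p^d(\kappa_*+5\delta)&\le\tfrac32\bar h+C\lambda^2p^d\big(\Op\varrho(u_B)+\delta\big)+C'\lambda^2H_B^0 .
\end{align*}
Let $\tilde h=\sum_{e\subset B}h_e/\#\{z\in p\Z^d:e\subset B+z\}$. The translates of $\tilde h$, like those of $\bar h$, sum to $H^0$. For small $\lambda$ we have $C'\lambda^2H^0_B\le\tilde h/8$. Take $\mathfrak h=\bar h+\tilde h$ and $\sk=\sk^\circ+\frac14(\tilde h-\bar h)+\lambda^2p^d(\kappa_*+5\delta)$.
\end{proof}

\section{Bounds on Walls and Cuts}\label{sec:walls}

\subsection{Scales and coarse observables}
Let $\xi>0$ be small, depending on the constants $c,C$, and set
\[
M=\lceil\xi^{-2}\rceil,\qquad\delta=\xi/M .
\]
Apply Proposition~\ref{prop:normal} with this $\delta$. Then let $\lambda$ be small depending on $\xi$, and let $T\le\delta\lambda^2$. Choose a multiple $R$ of $4p$ in $[\lambda^{-1},2\lambda^{-1}]$.

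Partition $\Z^d$ into \emph{cells} $Q$ of side $R$, and group them into \emph{blocks} $b$ of side $MR$. Let $Q^\circ$ be the concentric cube of side $R/2$, and $\bar Q$ the union of the $3^d$ cells around $Q$. We index blocks by $\Z^d$. Two cells or blocks are \emph{neighbours} if they share a face. For a finite set $V$ of blocks, $|V|$ is their number, $\bar V$ is the set of blocks at distance at most one from $V$, and $\partial V$ is the set of blocks of $V$ at distance one from $V^c$.

For any region $V$ put
\[
H'_V=\sum_{z\in p\Z^d:\,B+z\subset V}\tau_z\sk,\qquad \sH_V=\frac{H'_V}{M^{d-1}R^{d-2}},\qquad\theta=\frac T{M^{d-1}R^{d-2}} .
\]
Let $\sff$ be the limit, over large cubes $\Lambda$ of blocks, of $|\Lambda|^{-1}\min_\rho\{\av{\sH_\Lambda}_\rho-\theta\sS(\rho)\}$. Write $\nu_x^i=1-n_i\cdot s_x\geq0$. By \eqref{twosided} and \eqref{un},
\begin{equation}\label{upper}
0\le\sk\le C\mathfrak h+C\lambda^2p^d\Big(\delta+\frac1{|B|}\sum_{x\in B}\nu_x^i\Big)\qquad(1\le i\le q).
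\end{equation}
Using the bound on $T$ and the trial state $\Omega_{n_1}$, we get
\begin{equation}\label{small}
\theta\log\dim(\text{Hilbert space of a block})\le C\xi,\qquad|\sff|\le C\xi .
\end{equation}

Fix a unit vector $v$, depending only on $\cW$, such that the numbers $y_j=v\cdot n_j$ are distinct. Let $Y_Q$ be the average of $v\cdot s_x$ over $Q^\circ$, and set
\[
X_Q^j=(Y_Q-y_j)^2,\qquad X_b^j=M^{-d}\sum_{Q\subset b}X_Q^j .
\]
These operators are diagonal in the joint eigenbasis of the $v\cdot s_x$. We treat them as random variables in any given state.

\begin{lem}\label{lem:cell}
Write $\mathcal E(D)=R^{2-d}H'_D+\delta$. If the cells $Q,Q'$ are equal or neighbours, then
\begin{align}
\Op\varrho(u_{Q^\circ})+\Op|u_{Q^\circ}-u_{Q'^\circ}|^2&\le C\mathcal E(Q\cup Q'),\label{c1}\\
\min_jX_Q^j+(Y_Q-Y_{Q'})^2&\le C\mathcal E(Q\cup Q'),\label{c2}\\
\Op|u_Q-u_{Q^\circ}|^2\le C\mathcal E(\bar Q),\qquad R^{-d}\sum_{x\in Q}\nu^i_x&\le CX_Q^i+C\mathcal E(\bar Q).\label{c3}
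\end{align}
\end{lem}

\begin{proof}
By \eqref{twosided}, $H'_{Q\cup Q'}$ controls the exchange energy of the smallest box containing $Q^\circ\cup Q'^\circ$, and $H'_{\bar Q}$ controls $H_Q^0$. The bounds on differences of $u$'s thus follow from \eqref{uu} and Lemma~\ref{lem:basic}(ii). To complete \eqref{c1}, average
\[
\varrho(u_{Q^\circ})\le2\varrho(u_{B+z})+2|u_{B+z}-u_{Q^\circ}|^2
\]
over $z\in p\Z^d$ with $B+z\subset Q^\circ$. Use \eqref{twosided} for the first term. For the second, use \eqref{uu}, Lemma~\ref{lem:basic}(ii) and $|B|\ge1/\delta$.

For a polynomial $P$, separating coinciding sites gives
\[
\Op P(v\cdot u_{Q^\circ},v\cdot u_{Q'^\circ})=P(Y_Q,Y_{Q'})+O(R^{-d}).
\]
On bounded sets, $\min_j(y-y_j)^2$ is comparable to $\prod_j(y-y_j)^2$. So \eqref{c1} implies \eqref{c2}.

Finally, twice the average of $\nu_x^i$ over $Q$ equals $\Op|u_Q-n_i|^2+1-\Op|u_Q|^2$. By \eqref{mom}, $1-\Op|u_Q|^2\le C\mathcal E(\bar Q)$. Since the $y_j$ are distinct,
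\begin{equation}\label{sep}
|u-u'|^2\le C\big(\varrho(u)+\varrho(u')+(v\cdot u-v\cdot u')^2\big)\qquad(u,u'\in\R^3).
\end{equation}
Applying this to $u=u_{Q^\circ}$ and $u'=n_i$ completes \eqref{c3}.
\end{proof}

\subsection{The cost of a wall}
For a set $\Gamma$ of blocks define the diagonal operator
\[
\Phi_\Gamma=M^{1-d}\Big(\sum_{Q\subset\Gamma}\min_jX_Q^j+\sum_{\text{neighbours }Q,Q'\subset\Gamma}(Y_Q-Y_{Q'})^2\Big).
\]

\begin{lem}\label{lem:wall}
We have $\sH_\Gamma\ge c\Phi_\Gamma-C\xi|\Gamma|$. Moreover:
\begin{enumerate}
\item[(i)] if $\min_jX_b^j\ge\xi/2$, then $\Phi_{\{b\}}\ge c\xi^{1-1/d}$;
\item[(ii)] if $b,b'$ are neighbours, $j\ne j'$ and $X_b^j,X_{b'}^{j'}\le2\xi$, then $\Phi_{\{b,b'\}}\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim is the sum of the inequalities \eqref{c2}. Colour each cell by an index $j$ minimizing $X_Q^j$. The number of neighbouring pairs with different colours is at most $CM^{d-1}\Phi_\Gamma$.

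In (i) we may assume $\Phi_{\{b\}}\le1$. Then the average of $\min_jX_Q^j$ over $b$ is at most $1/M\le\xi/4$. So, for each $j$, a fraction at least $c\xi$ of the cells has a colour other than $j$. Some colour therefore occupies a fraction between $c\xi$ and $\frac12$. A set of $N\le M^d/2$ points of $\{1,\dots,M\}^d$ has at least $cN^{1-1/d}$ boundary edges inside that cube \cite{BL}. This gives (i).

In (ii), all but a fraction $C\xi$ of the cells have colour $j$ in $b$ and colour $j'$ in $b'$. Hence at least half of the $M^{d-1}$ lines of cells through both blocks contain a change of colour.
\end{proof}

\subsection{The cost of a cut}
Let $\sH_V^+$ be defined like $\sH_V$, but with all terms for which $B+z$ meets $V$.

\begin{prop}\label{prop:cut}
There is a constant $C_0\ge1$, independent of $\xi$, with the following property. Let $V$ be a finite set of blocks, $\rho$ a state on $V$, and $1\le i\le q$. There is a state $\rho'$ on $V$, in which all spins within distance $R$ of $V^c$ are in the state $|n_i\rangle$, such that
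\[
\av{\sH_V^+}_{\rho'\otimes\Omega_{n_i}}-\theta\sS(\rho')\le\av{\sH_V}_\rho-\theta\sS(\rho)+C_0|\log\xi|\sum_{b\in\partial V}\big(\av{X_b^i}_\rho+\xi\big).
\]
\end{prop}

\begin{proof}
\emph{Construction.} Let $\dep(x)=\dist([x],V^c)$. A cell has \emph{level} $l$ if its sites have depth in $((l-1)R,lR]$. Set $\epsilon=|\log\xi|/M$ and $r=\lceil(R/\xi)^{1/2}\rceil$. Choose a random $J\ge3$ with $\Prob(J=l)=\epsilon(1-\epsilon)^{l-3}$, and then $t$ uniformly in $\{JR+1,\dots,(J+1)R\}$.

Measure the spins in $D=\{x\in V:\dep(x)\le t\}$ as in Section~\ref{sec:two}. For $x\in D$ with $\dep(x)\ge t-R$, put $u(x)=u_{w_x}$, where
\[
w_x(y)\ \text{is proportional to}\ \mathbf 1_D(y)\big(1-|[x]-[y]|/r\big)_+ .
\]
The set $D\cup V^c$ is a union of cubes of side greater than $r$, so the normalizing sum is at least $cr^d$. Thus $w_x\le Cr^{-d}$, and $|w_x-w_{x'}|\le Cr^{-d-1}$ for bonds $\{x,x'\}$. For $x\in D$ set
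\[
\tilde u(x)=n_i+\Big(1-\frac{t-\dep(x)}R\Big)_+\big(u(x)-n_i\big).
\]

Choose $a$ uniformly in the ball of radius $\frac12$ in $\R^3$. Let $\Pi_a(u)$ be the point where the ray from $a$ through $u$ meets $\Sph$. Then $\Pi_a$ is the identity on $\Sph$, and $|\Pi_au-\Pi_au'|\le C|u-u'|/|u-a|$. Since $|\cdot|^{-2}$ is locally integrable in $\R^3$,
\begin{equation}\label{proj}
\E_a|\Pi_au-\Pi_au'|^2\le C|u-u'|^2 .
\end{equation}
Prepare each spin $x\in D$ in the coherent state with direction $m(x)=\Pi_a\tilde u(x)$. Let $\rho'$ be the average of the resulting states over all random choices and outcomes. For fixed $t$, the averaged state has the same marginal as $\rho$ on $V\setminus D$.

\emph{The transition layer.} Fix $J$. Let $L$ be the union of the cells of levels $J-1,\dots,J+2$, and $\mathcal N$ their number. Let $L^+$ be the union of the levels $J-2,\dots,J+3$. Brackets below refer to $\rho$.

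A bond $\{x,x'\}\subset D$ has exchange energy $\frac12|m(x)-m(x')|^2$. This vanishes unless both depths are at least $t-R$. In that case \eqref{proj} bounds its mean by
\[
C\,\E|u(x)-u(x')|^2+CR^{-2}\,\E|u(x)-n_i|^2 .
\]
Since $w_x-w_{x'}$ has sum zero,
\[
\E|u(x)-u(x')|^2\le Cr^{-2d-2}\Big(r^d+\sum_{y\ne y'}\av{h_{yy'}}\Big),
\]
where $y,y'$ range within distance $r+1$ of $x$. By Lemma~\ref{lem:basic}(ii) and \eqref{un}, the bonds inside $D$ contribute in total at most
\[
C\av{H_L^0}+CR^{-2}\sum_{x\in L}\av{\nu_x^i}+CR^dr^{-d-2}\mathcal N .
\]

Consider next a bond $\{x,y\}$ with $\dep(x)=t$ and $\dep(y)=t+1$. Conditionally on the outcomes, the expectation of $s_y$ lies in the unit ball. It is therefore the mean of a random unit vector $\hat n$, which we take independent of $a$. By \eqref{proj} and \eqref{mom}, the mean energy of the bond is
\[
\tfrac12\E|m(x)-\hat n|^2\le C\,\E|u(x)-\hat n|^2\le Cr^{-d}+C\sum_{x'}w_x(x')\av{h_{x'y}} .
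\]
A given $y$ has depth $t+1$ with probability at most $1/R$. Cover by boxes of side $Cr$ with bounded overlap and use Lemma~\ref{lem:basic}(ii). On average over $t$, these bonds contribute at most
\[
Cr^2R^{-1}\av{H_L^0}+CR^{d-1}r^{-d}\mathcal N .
\]

By \eqref{proj} and \eqref{un}, the new expectation of $\sum_{x\in L}\nu_x^i$ is at most $C\sum_{x\in L}\av{\nu_x^i}+CR^dr^{-d}\mathcal N$.

Now sort the terms $\tau_z\sk$ meeting $V$ into three classes. Those supported in $V\setminus D$ keep their expectation. Those supported in $\{\dep\le t-R\}$ see only $|n_i\rangle$, and cost at most $C\delta\lambda^2p^d$ each. The rest are supported in $L$, and we apply \eqref{upper} to them. We have $r^2/R\le C/\xi$ and, because $d\ge2$, also $Rr^{-d}\le\xi$ and $R^2r^{-d-2}\le\xi^2$. By \eqref{c3}, the last two classes together cost at most
\begin{equation}\label{layer}
\frac C\xi\av{H'_{L^+}}+CR^{d-2}\Big(\sum_{Q\subset L}\big(\av{X_Q^i}+\xi\big)+\delta\,\#\{Q\subset V\text{ of level}\le J+2\}\Big).
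\end{equation}
The entropy decreases by at most twice the logarithm of the dimension of the Hilbert space of $D$. Multiplied by $T$, this is bounded by the last term of \eqref{layer}. Averaging over $t$ and $J$ can only increase the entropy.

\emph{Averaging over $J$.} Take a term of $H'_V$, and let $l$ be the lowest level met by its box. It belongs to the first class only if $J<l$. It appears in $H'_{L^+}$ only if $l-3\le J\le l+2$, which has probability at most $C\epsilon\,\Prob(J\ge l)$. Since $C\epsilon/\xi\le1$, its total coefficient is at most one. As $\sk\ge0$, the first class and the first term of \eqref{layer} together contribute at most $\av{H'_V}$.

A cell of level $l$ lies in $L$ with probability at most $C\epsilon e^{-\epsilon l}$, and $\Prob(l\le J+2)\le Ce^{-\epsilon l}$. At most $(2k)^d|\partial V|$ blocks lie at distance $k$ from $V^c$, and their cells satisfy $e^{-\epsilon l}\le\xi^{k-1}$. For $k\ge2$ we use $X_Q^i\le4$. The remaining terms of \eqref{layer} thus have mean at most
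\[
CR^{d-2}M^d\Big(\epsilon\sum_{b\in\partial V}\big(\av{X_b^i}+\xi\big)+\delta|\partial V|\Big).
\]
Divide by $M^{d-1}R^{d-2}$, and recall that $\epsilon M=|\log\xi|$ and $\delta M=\xi$.
\end{proof}

\section{Contour Estimates}\label{sec:contours}

For a finite set $V$ of blocks, a state $\rho$ on $V$ and $1\le i\le q$, define
\[
\cF_i(V,\rho)=\Big\langle\sH_V+\sum_{b\in\partial V}\sB_b^i\Big\rangle_\rho-\theta\sS(\rho),\qquad\sB_b^i=C_0|\log\xi|\,\big(X_b^i+3^{d+2}\xi\big).
\]
The aim of this section is the following bound, which has no error proportional to the volume.

\begin{prop}\label{prop:LB}
For all $V$, $\rho$ and $i$, we have $\cF_i(V,\rho)\ge\sff\,|V|$.
\end{prop}

\subsection{Labels, patterns and contours}
Fix $V$ and $i$. A block $b\in V$ has \emph{label} $\ell_b=j$ if $X_b^j\le\xi$, and $\ell_b=0$ if there is no such $j$. This is unambiguous, since $X_b^j+X_b^{j'}\ge c$ for $j\ne j'$. Outside $V$ we set $\ell_b=i$.

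A \emph{pattern} $\bp=(\Gamma,\pi)$ consists of $\Gamma\subset V$ and $\pi:\bar\Gamma\to\{0,\dots,q\}$, with $\pi=i$ outside $V$, such that:
\begin{enumerate}
\item[(a)] each $b\in\Gamma$ has $\pi_b=0$ or has a neighbour $b'\in\Gamma\cup V^c$ with $\pi_{b'}\ne\pi_b$;
\item[(b)] for each nearest-neighbour component $V'$ of $V\setminus\Gamma$ there is $j(V')\ne0$ with $\pi=j(V')$ on $V'\cap\bar\Gamma$, and $j(V')=i$ if $V'$ meets $\partial V\setminus\bar\Gamma$.
\end{enumerate}
The empty pattern is allowed. We write $|\bp|=|\Gamma|$, and say that $\bp$ \emph{occurs} if $\ell=\pi$ on $\bar\Gamma$. A Lipschitz measure of its failure to occur is $N_\bp=\sum_{b\in\bar\Gamma\cap V}N_b(\pi_b)$, where
\[
N_b(j)=\min\{1,(X_b^j/\xi-1)_+\}\quad(j\ge1),\qquad N_b(0)=\min\{1,(2-2\min_jX_b^j/\xi)_+\}.
\]
If $\bp$ occurs, then $N_\bp=0$.

Given the labels, call $b\in V$ \emph{defective} if $\ell_b=0$ or if a neighbour has a different label. A \emph{contour} is a component $\gamma$ of the defective set, where blocks at distance one count as connected, together with the labels on $\bar\gamma$. There are at most $C^k$ possible contours with $k$ blocks whose bounding box contains a given block.

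Let $\varphi(b)\in\R^{q+1}$ be the standard basis vector with index $\ell_b$, and let $\varphi_\infty$ be its value outside $V$. Every edge on which $\nabla\varphi\ne0$ touches a contour, and each plaquette touches at most one contour. So the restriction of $\nabla\varphi$ to the edges touching $\gamma$ is curl free. Since $d\ge2$, it is the gradient of a function $\varphi_\gamma$ that vanishes outside the bounding box of $\gamma$. This function is determined by the contour, and
\begin{equation}\label{dec}
\varphi=\varphi_\infty+\sum_\gamma\varphi_\gamma .
\end{equation}

\begin{lem}\label{lem:adm}
Let $\Gamma$ be a union of contours. If $\varphi_\infty+\sum_{\gamma\subset\Gamma}\varphi_\gamma$ agrees with $\varphi$ on $\bar\Gamma\cup V^c$, then $(\Gamma,\ell|_{\bar\Gamma})$ is a pattern.
\end{lem}

\begin{proof}
Property (a) follows from the definition of a contour. The partial sum is constant on each component $V'$. The blocks of $V'\cap\bar\Gamma$ are not defective, so they carry one common non-zero label. If $b\in\partial V\setminus\bar\Gamma$, the partial sum is constant on the $3^d$ blocks around $b$. One of these lies outside $V$, so the constant is $\varphi_\infty$. This proves (b).
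\end{proof}

\subsection{The Peierls condition}

\begin{lem}\label{lem:peierls}
Suppose that Proposition~\ref{prop:LB} holds for all proper subsets of $V$. There are $g,C_1>0$, depending on $\xi$ but not on $V$ or $\lambda$, such that for every non-empty pattern and every state $\rho$,
\[
\cF_i(V,\rho)\ge\sff\,|V|+g\,\av{4|\bp|-C_1N_\bp}_\rho .
\]
\end{lem}

\begin{proof}
If $V'$ is a component of $V\setminus\Gamma$, each block of $\partial V'$ lies in $\bar\Gamma$ or in $\partial V\setminus\bar\Gamma$. Use (b), positivity of $\sk$, subadditivity of the entropy and \eqref{small}. This gives
\[
\cF_i(V,\rho)\ge\sum_{V'}\cF_{j(V')}(V',\rho|_{V'})+\Big\langle\sH_\Gamma+\sum_{b\in\Gamma\cap\partial V}\sB_b^i-\sum_{b\in(\bar\Gamma\cap V)\setminus\Gamma}\sB_b^{\pi_b}\Big\rangle_\rho-C\xi|\Gamma| .
\]
The first sum is at least $\sff\,|V|-C\xi|\Gamma|$. The subtracted sum is at most $C|\log\xi|(\xi|\Gamma|+N_\bp)$.

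Call a \emph{source} any of the following: a block of $\Gamma$ with $\pi_b=0$; two neighbours in $\Gamma$ with distinct non-zero values of $\pi$; a block of $\Gamma\cap\partial V$ with $\pi_b\notin\{0,i\}$. By (a), every block of $\Gamma$ is within distance one of a source. So there are at least $c|\Gamma|$ disjoint sources.

Suppose that $N_b(\pi_b)<1$ on the blocks of a source. For the first two types, Lemma~\ref{lem:wall} gives a contribution $c\xi^{1-1/d}$ to $\Phi_\Gamma$. For the third type, $\sB_b^i\ge c$. Hence
\[
\sH_\Gamma+\sum_{b\in\Gamma\cap\partial V}\sB_b^i\ge c\xi^{1-1/d}\big(c|\Gamma|-N_\bp\big)-C\xi|\Gamma| .
\]
Since $\xi|\log\xi|\ll\xi^{1-1/d}$, the claim follows with $g=c\xi^{1-1/d}$.
\end{proof}

To obtain probabilities, we perform a measurement whose cost is proportional to the size of the pattern it returns.

\begin{lem}\label{lem:prob}
Under the hypothesis of Lemma~\ref{lem:peierls}, let $F_*=\min\{\sff\,|V|,\min_\rho\cF_i(V,\rho)\}$. For every state $\rho$ and every set $\mathfrak P$ of patterns containing the empty one,
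\[
\E_\rho\max\{|\bp|:\bp\in\mathfrak P\text{ occurs}\}\le\frac{\cF_i(V,\rho)-F_*}g+\log Z_0,\qquad Z_0=\sum_{\bp\in\mathfrak P}e^{-|\bp|/\xi}.
\]
\end{lem}

\begin{proof}
Define positive diagonal operators $\chi_\bp$ and $Z$ by
\[
\chi_\bp^2=Z^{-1}\exp\big((|\bp|-C_1N_\bp)/\xi\big),\qquad\sum_{\bp\in\mathfrak P}\chi_\bp^2=1 .
\]
Put $P_\bp=\av{\chi_\bp^2}_\rho$ and $\rho_\bp=\chi_\bp\rho\chi_\bp/P_\bp$. Let $\E$ refer to the joint law $\rho(\sigma,\sigma)\chi_\bp(\sigma)^2$ of a basis configuration $\sigma$ and a pattern.

\emph{Energy.} Write $\sk_z=\tau_z\sk$. The operator $\sum_\bp\chi_\bp\sk_z\chi_\bp-\sk_z$ has matrix elements
\[
-\tfrac12\,\sk_z(\sigma,\sigma')\sum_\bp\big(\chi_\bp(\sigma)-\chi_\bp(\sigma')\big)^2 .
\]
These vanish unless $\sigma=\sigma'$ outside $B+z$. In that case $N_\bp$ changes by at most $C'R^{-d}$, and it changes only if $\bar\Gamma$ meets $B+z$. The vector $(\chi_\bp(\sigma'))_\bp$ is thus obtained from $(\chi_\bp(\sigma))_\bp$ by multiplying those entries by $1+O(C'R^{-d})$ and normalizing. Normalizing at most doubles the distance to a given unit vector. Hence
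\[
\sum_\bp\big(\chi_\bp(\sigma)-\chi_\bp(\sigma')\big)^2\le C'R^{-2d}\sum_{\bp:\ \bar\Gamma\text{ meets }B+z}\chi_\bp(\sigma)^2 .
\]
A Hermitian matrix is bounded above by the diagonal matrix of its absolute row sums. Each pattern is counted for at most $C'R^d|\bp|$ values of $z$. Therefore, for small $\lambda$,
\[
\sum_\bp P_\bp\av{\sH_V}_{\rho_\bp}-\av{\sH_V}_\rho\le C'R^{2-2d}\,\E|\bp|\le g\,\E|\bp| .
\]
The boundary terms commute with the $\chi_\bp$.

\emph{Entropy.} The Shannon entropy of any probability vector $P'$ on $\mathfrak P$ satisfies
\begin{equation}\label{gibbs}
\mathrm{Ent}(P')\le\xi^{-1}\sum_\bp P'_\bp|\bp|+\log Z_0 .
\end{equation}
We have $\rho=\sum_\bp\rho^{1/2}\chi_\bp^2\rho^{1/2}$, and the summands have the same spectra as the $P_\bp\rho_\bp$. Hence $\sS(\rho)\le\sum_\bp P_\bp\sS(\rho_\bp)+\mathrm{Ent}(P)$. As $\theta\le g\xi$ for small $\lambda$, we conclude that
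\[
\sum_\bp P_\bp\,\cF_i(V,\rho_\bp)\le\cF_i(V,\rho)+2g\,\E|\bp|+g\xi\log Z_0 .
\]

The left side is at least $F_*+g\,\E(4|\bp|-C_1N_\bp)$. This follows from Lemma~\ref{lem:peierls}, and from the definition of $F_*$ for the empty pattern. Thus
\[
\E\big(2|\bp|-C_1N_\bp\big)\le g^{-1}\big(\cF_i(V,\rho)-F_*\big)+\xi\log Z_0 .
\]
Applying \eqref{gibbs} to $P'_\bp=\chi_\bp(\sigma)^2$ and averaging over $\sigma$ gives
\[
\xi\,\E\log Z\le\E\big(2|\bp|-C_1N_\bp\big)+\xi\log Z_0 .
\]
Finally, $\xi\log Z\ge|\bp|$ whenever $\bp\in\mathfrak P$ occurs, and $2\xi\le1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:LB}}
Suppose that the proposition fails. Take a counterexample $(V,i)$ with $|V|$ minimal, and let $\rho$ minimize $\cF_i(V,\cdot)$. Then $\cF_i(V,\rho)=F_*<\sff\,|V|$. Lemma~\ref{lem:prob} with $\mathfrak P=\{\emptyset,\bp\}$ gives
\begin{equation}\label{single}
\Prob_\rho(\bp\text{ occurs})\le e^{-|\bp|/\xi}.
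\end{equation}

\emph{The minimizer is in phase $i$.} Suppose $\ell_{b_1}\ne i$. By \eqref{dec}, some contour $\gamma_1$ has $b_1$ in its bounding box. Assume that $\gamma_1,\dots,\gamma_k$ have been chosen, with union $\Gamma$. If the condition of Lemma~\ref{lem:adm} holds, stop. Otherwise let $b_{k+1}$ be the first block of $\bar\Gamma\cup V^c$, in a fixed enumeration, at which it fails. This block is determined by the chosen contours. By \eqref{dec}, it lies in the bounding box of a further contour $\gamma_{k+1}$.

The procedure ends with an occurring pattern. At each step, the sum of $e^{-|\gamma|/\xi}$ over the possible choices of $\gamma$ is at most $Ce^{-1/\xi}$. By \eqref{single},
\[
\Prob_\rho(\ell_{b_1}\ne i)\le\sum_{k\ge1}(Ce^{-1/\xi})^k\le\xi/4 .
\]
Since $X_b^i\le4$, we obtain
\begin{equation}\label{phase}
\av{X_b^i}_\rho\le2\xi\qquad\text{for all }b\in V .
\end{equation}

\emph{Tiling space with pieces of the minimizer.} Let $\Lambda$ be a large cube of blocks. Put the translates $V+z$ that meet $\Lambda$ in uniformly random order. Assign each block of $\Lambda$ to the first translate containing it. For $V+z\subset\Lambda$, write the assigned part as $V_z+z$ with $V_z\subset V$.

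Each block lies in $|V|$ translates, so $\Prob(b\in V_z)=1/|V|$ for $b\in V$. If $b,b+k\in V$ and $|k|=1$, both belong to $V_z$ with probability $1/|V\cup(V+k)|\ge1/(|V|+|\partial V|)$. Hence
\begin{equation}\label{bdry}
\Prob(b\in\partial V_z)\le\frac1{|V|}\Big(\mathbf 1_{\partial V}(b)+3^d\frac{|\partial V|}{|V|}\Big).
\end{equation}
Positivity of $\sk$ gives $\E\av{\sH_{V_z}}_\rho\le\av{\sH_V}_\rho/|V|$. For the entropy, order the blocks of $V$. Let $\sS_b$ be the conditional entropy of $b$ given all earlier blocks of $V$. By strong subadditivity \cite{LR}, conditioning on fewer blocks does not decrease a conditional entropy. So $\sS(\rho|_{V_z})\ge\sum_{b\in V_z}\sS_b$, and $\E\,\sS(\rho|_{V_z})\ge\sS(\rho)/|V|$.

Apply Proposition~\ref{prop:cut} to each $\rho|_{V_z}$ and translate by $z$. Form the tensor product, with $|n_i\rangle$ on the remaining $o(|\Lambda|)$ blocks. A term that meets two different pieces sees only $|n_i\rangle$. Thus the free energy of the product is at most the sum of the left sides in Proposition~\ref{prop:cut}, plus $o(|\Lambda|)$.

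There are $|\Lambda|-o(|\Lambda|)$ translates contained in $\Lambda$. Take expectations, divide by $|\Lambda|$ and let $\Lambda$ grow. By \eqref{phase} and \eqref{bdry},
\[
\sff\,|V|\le\av{\sH_V}_\rho-\theta\sS(\rho)+C_0|\log\xi|\sum_{b\in\partial V}\big(\av{X_b^i}_\rho+\xi+3^{d+1}\xi\big)\le\cF_i(V,\rho).
\]
This contradicts the choice of $V$. \qed

\section{Proof of the Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose $\xi$ small depending on $\eta$. Proposition~\ref{prop:normal} and \eqref{small} give $\mathfrak f=-\kappa_*\lambda^2+O(\delta\lambda^2)$, which is (iii).

Let $\omega$ be an ergodic equilibrium state, and set $\omega'(\cdot)=\omega(U\cdot U^*)$. This state is invariant under block translations. For a large cube $\Lambda$ of blocks, let $\rho_\Lambda=U^*(\omega|_\Lambda)U$, using the circuit on $\Lambda$ viewed as a torus. This state agrees with $\omega'$ away from the boundary and has the entropy of $\omega|_\Lambda$. Hence
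\[
\cF_1(\Lambda,\rho_\Lambda)=\sff\,|\Lambda|+o(|\Lambda|).
\]
By \eqref{small}, the average of $\omega'(\mathcal E(\bar Q))$ over the cells of a block is at most $C\xi$. By Proposition~\ref{prop:LB}, Lemma~\ref{lem:prob} applies to $V=\Lambda$ and $i=1$, with $F_*=\sff\,|\Lambda|$.

For $l\ge0$, let $\Gamma_l$ be the union of the contours of diameter at least $l$. Take a contour $\gamma\subset\Gamma_l$ and a contour $\gamma'$ of diameter less than $l$. The set $\bar\gamma$ is nearest-neighbour connected, avoids $\gamma'$, and leaves the bounding box of $\gamma'$. So $\varphi_{\gamma'}=0$ on $\bar\gamma$. It also vanishes on $\Lambda^c$. By Lemma~\ref{lem:adm}, $\Gamma_l$ carries an occurring pattern.

Let $\mathfrak P$ consist of all patterns that can arise in this way for the given $l$. Then $\log Z_0\le|\Lambda|\sum_{k>l}C^ke^{-k/\xi}$, and Lemma~\ref{lem:prob} yields
\begin{equation}\label{density}
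\limsup_{\Lambda}|\Lambda|^{-1}\,\E_{\rho_\Lambda}|\Gamma_l|\le e^{-(l+1)/(2\xi)} .
\end{equation}

Fix $k\in\Z^d$ and $l_0\ge1$. If $\ell_b=0$, then $b\in\Gamma_0$. If $\ell_b\ne\ell_{b+k}$, then \eqref{dec} leaves two possibilities. Either $\Gamma_{l_0}$ meets a fixed shortest lattice path from $b$ to $b+k$, or one of these two blocks lies in the bounding box of a contour of diameter less than $l_0$. Average over $b\in\Lambda$, use \eqref{density}, and then let $l_0\to\infty$. Uniformly in $k$,
\[
\Prob_{\omega'}\big(\ell_b=0\text{ or }\ell_b\ne\ell_{b+k}\big)\le3\sum_{l\ge0}(l+1)^de^{-(l+1)/(2\xi)}\le\xi .
\]

It follows that the average of $\omega'((Y_Q-Y_{Q'})^2)$ over cells $Q\subset b$ and $Q'\subset b+k$ is at most $C\xi$. By \eqref{sep} and Lemma~\ref{lem:cell}, the same bound holds for the average of
\[
\omega'\big(\Op|u_Q-u_{Q'}|^2+\Op\varrho(u_Q)\big).
\]
Average over $k$ such that $b+k$ fills a large cube $\Lambda$. By Jensen's inequality, $\omega'(\Op\varrho(u_\Lambda))\le C\xi$.

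Let $m$ be the average of $\omega(s_x)$ over a unit cell. Ergodicity and $\|Us_xU^*-s_x\|\le C'\lambda$ give $\limsup_\Lambda\omega'(\Op|u_\Lambda-m|^2)\le C'\lambda\le\xi$. Therefore $|m-n_j|\le C\sqrt\xi$ for some $j$. The numbers $\omega(\nu_x^j)$ are non-negative and have average $1-n_j\cdot m$ over a unit cell. So for every $x$,
\[
|\omega(s_x)-n_j|^2\le2\,\omega(\nu_x^j)\le C\sqrt\xi .
\]
This proves (i).

For $x\neq y$ we have $h_{xy}\le C(\nu_x^j+\nu_y^j)$, because the kernel of the right side lies in the kernel of $h_{xy}$. This gives (ii) for ergodic states, the case $x=y$ being trivial. The Krein--Milman theorem extends it to all equilibrium states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KH}]
With their standard unit cells, the three lattices satisfy our assumptions on the graph. Each site meets equally many bonds of each direction, so \eqref{iso} holds.

Since $\zeta\cdot\zeta=0$, we have $\zeta\cdot K_e\zeta=\pm\zeta_\gamma^2$ on bonds of direction $\gamma$. Hence $\kappa(n)=\mathcal Q(\zeta_1^2,\zeta_2^2,\zeta_3^2)$, where $\mathcal Q$ is the Hermitian extension of a real quadratic form on the plane $\{z_1+z_2+z_3=0\}$. This form is finite, because $\mathcal D$ controls differences of values of $f$. It is positive definite, because the values of $f$ on the three bond classes can be chosen freely.

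A lattice rotation of order three permutes the bond directions cyclically. So $\mathcal Q$ is invariant under a rotation of that plane by $2\pi/3$, and $\mathcal Q(z)=\mathfrak c|z|^2$ with $\mathfrak c>0$. The formula for $\kappa$ follows from $|\zeta_\gamma|^2=1-(n\cdot\mathbf e_\gamma)^2$. Its maxima are the six points $\pm\mathbf e_\gamma$, and they are non-degenerate.

The Hamiltonian is invariant under spin rotations by $\pi$ about the three axes. It is also invariant under the lattice rotation above, combined with the cyclic permutation of the spin axes. These symmetries map ergodic equilibrium states to ergodic equilibrium states, and they act transitively on $\cW$. Since one such state exists, all six directions occur.
\end{proof}

\appendix
\section{The Two-Magnon Problem on the Cubic Lattice}\label{app}

Put $F(z)=f(0,z)$. Then $\mathcal D(f)=4S\av{F,\mathcal LF}$, where $\mathcal L\ge0$ is the graph Laplacian of $\Z^3$ with weight $1-\frac1{2S}$ on the six edges at the origin. Let $\mathsf q$ equal $\zeta_\gamma^2$ at the two neighbours of the origin in direction $\gamma$, and zero elsewhere. Then $\kappa(n)=\av{\mathsf q,\mathcal L^{-1}\mathsf q}/(16S)$.

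Since $\sum_\gamma\zeta_\gamma^2=0$, the free solution $F_0=(-\Delta)^{-1}\mathsf q$ vanishes at the origin. At the six neighbours it equals $\gamma_0\mathsf q$, where
\[
\gamma_0=\int_{[-\pi,\pi]^3}\frac{(\cos k_1-\cos k_2)^2}{2\sum_j(1-\cos k_j)}\,\frac{dk}{(2\pi)^3}\in(0,1).
\]
Thus $\mathcal LF_0=(1-\frac{\gamma_0}{2S})\mathsf q$, and
\[
\mathfrak c=\frac{\gamma_0}{4(2S-\gamma_0)} .
\]
The leading term $\gamma_0/(8S)$ is the value for non-interacting magnons. The shift in the denominator comes from their scattering.

\end{document}
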